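\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\f}{\mathfrak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Degenerate Berger algebras which are not holonomy algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that Berger's criteria are not sufficient for a subalgebra of
$\f{so}(p,q)$ to be the holonomy algebra of a pseudo-Riemannian metric.
Indecomposable counterexamples exist whenever $p,q\geq 3$ and $p+q\geq 22$.
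The criteria remain insufficient if they are prolonged to any finite order,
or if one asks for a single surjective curvature tensor. They also fail for
pseudo-K\"ahler and pseudo-hyper-K\"ahler metrics of index $4$, the least
index at which this can happen.
\end{abstract}

\section{Introduction}

Which subalgebras of $\f{so}(p,q)$ are holonomy algebras? This is one of the
basic problems of pseudo-Riemannian geometry, and the standard approach to
it goes back to Berger \cite{Ber}. By the Ambrose-Singer holonomy theorem
\cite{AS}, a holonomy algebra $\f{h}$ is spanned by the values of the
$\f{h}$-valued algebraic curvature tensors. An algebra with this property is
called a \textit{Berger algebra}. If the metric is not locally symmetric,
the second Bianchi identity must in addition have a non-zero formal
solution. Classifications proceed in two steps: one lists the algebras
passing these tests, and then looks for a metric realizing each of them.

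In the main cases where this programme has been completed, the second step
has discarded nothing. All irreducible Berger algebras are holonomy algebras
(see \cite{Bry}, \cite{MS}, \cite{Sch}). The same is true of the Lorentzian
ones, by the work of Leistner \cite{Lei} and Galaev \cite{Gal1}, and of the
Lorentz-K\"ahler ones \cite{Gal2}. Bolsinov and Tsonev \cite{BT} realized a
large family in arbitrary signature, starting from a curvature tensor which
is onto the algebra. For pseudo-hyper-K\"ahler metrics of index $4$ the
first step was taken by Bezvitnaya \cite{Bez}. We refer to \cite{GL} for a
survey. The general question is whether every Berger algebra is a holonomy
algebra. We know of no earlier counterexample, and our purpose is to answer
this question in the negative.

More precisely, we construct indecomposable algebras which satisfy both
criteria of Berger, are not the holonomy algebra of any smooth metric, and
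have the following further properties.
\begin{enumerate}
\item They exist in every signature $(p,q)$ with $p,q\geq3$ and
$p+q\geq22$ (Corollary \ref{cor all}).
\item For any given $k$, there is one of index $3$ which is spanned by the
values of the formal $k$-th derivatives of the curvature (Theorem
\ref{thm main}).
\item There is one which is the image of a single curvature tensor (Theorem
\ref{thm quad}). Here the obstruction is quadratic in the curvature.
\item There is one inside $\f{sp}(p,q)\subset\f{su}(2p,2q)$ for all
$p\geq1$, $q\geq5$ (Theorem \ref{thm hk}). Hence the realization theorem of
\cite{Gal2} does not extend to the next index, and not every Berger
subalgebra of $\f{sp}(1,q)$ is realized.
\end{enumerate}
For a class of two-step nilpotent algebras we also obtain a necessary and
sufficient condition (Theorem \ref{thm metric}).

The method has a parallel in the study of complex plane waves by Castrill\'on
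L\'opez and Luj\'an \cite{CL}. They work with equations of the form
$\theta\wedge R(\cdot,\cdot,W,U)=0$, with $\theta$ a null $1$-form. Two such
equations reduce the curvature to a \textit{profile}, which depends only on
the coordinates transverse to a parallel foliation. The profile satisfies a
differential equation and determines the holonomy. In the quaternionic case
there are so many equations that the curvature vanishes. We apply a similar
mechanism to one component of the curvature, and choose the algebra so that
the wedge equations follow from the holonomy assumption alone. The equation
for the profile then has too few solutions to fill the algebra.

Section $2$ contains the definitions and two elementary lemmas. In Section
$3$ we introduce the profile, construct the metric associated with it, and
give the examples of index $3$. Section $4$ is devoted to the quadratic
obstruction, and Section $5$ to the pseudo-K\"ahler and
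pseudo-hyper-K\"ahler case.

\section{Preliminaries}

Manifolds are connected and of class $C^\infty$, and need not be complete.
Let $V$ be a real vector space with an inner product of signature $(p,q)$,
where $p$ is the index. We identify $A\in\f{so}(V)$ with the $2$-form
$\la A\,\cdot,\cdot\ra$. A subalgebra $\f{h}\subset\f{so}(V)$ is a
\textit{holonomy algebra} if some linear isometry $V\to T_xM$ carries it
onto the Lie algebra of the holonomy group of a pseudo-Riemannian manifold
$M$ at $x$. It is \textit{indecomposable} if it preserves no non-degenerate
subspace other than $0$ and $V$.

The space of algebraic curvature tensors of $\f{h}$ is
$$K(\f{h})=\{R\in\Lambda^2V^*\otimes\f{h}\,:\,R(x,y)z+R(y,z)x+R(z,x)y=0\}.$$
Equivalently, it consists of the symmetric tensors
$\sum_s\varphi_s\otimes\psi_s\in\f{h}\otimes\f{h}$ with
$\sum_s\varphi_s\wedge\psi_s=0$. In particular
$\varphi\otimes\varphi\in K(\f{h})$ if $\varphi\in\f{h}$ is a decomposable
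$2$-form.

\begin{definition}
For $k\geq0$, let $K^k(\f{h})$ be the space of closed $\f{h}$-valued
$2$-forms on $V$ whose coefficients are homogeneous polynomials of degree
$k$, and which belong to $K(\f{h})$ at every point. We call $\f{h}$ a
\textit{Berger algebra of order $k$} if the values of these forms span
$\f{h}$, and \textit{non-symmetric} if $K^1(\f{h})\neq0$.
\end{definition}

Order $0$ is the usual notion of Berger algebra. The space $K^1(\f{h})$
consists of the formal solutions of the second Bianchi identity, so
$K^1(\f{h})\neq0$ is Berger's second criterion. Taking partial derivatives
shows that order $k$ implies all lower orders.

We use the holonomy theorem in the following form (see \cite{AS} and
\cite[Ch.~II, \S\S7--8, Ch.~III, \S2]{KN}).

\begin{theorem}\label{thm AS}
Let $\f{h}\subset\f{so}(V)$ be a holonomy algebra, and let $Q$ be the
holonomy bundle of a metric realizing it. Then $Q$ is connected. Its
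canonical form $\theta$ maps every tangent space onto $V$, its connection
form $\omega$ is $\f{h}$-valued, and
$$d\theta+\omega\wedge\theta=0,\qquad \Omega\wedge\theta=0,\qquad
\text{where }\ \Omega=d\omega+\omega\wedge\omega.$$
The values of $\Omega$ span $\f{h}$.
\end{theorem}

The next facts are seen by completing $\theta^1,\theta^2,\theta^3$ to a
basis. The first two are the ones used in \cite{CL}.

\begin{lemma}\label{lem wedge}
Let $\theta^1,\theta^2,\theta^3$ be linearly independent covectors, $\alpha$
a $2$-form and $\eta$ a covector.
\begin{enumerate}
\item If $\theta^1\wedge\alpha=\theta^2\wedge\alpha=0$, then $\alpha$ is a
multiple of $\theta^1\wedge\theta^2$.
\item If $\theta^i\wedge\alpha=0$ for $i=1,2,3$, then $\alpha=0$.
\item If $\eta\wedge\theta^i\wedge\theta^j=0$ for all $i,j$, then $\eta=0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem indec}
Let $\f{h}\subset\f{so}(V)$ consist of nilpotent endomorphisms, and let $U$
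be a subspace containing all vectors annihilated by $\f{h}$. Suppose that
whenever $v_1,v_2$ are linearly independent modulo $U^\perp$, there is
$A\in\f{h}$ with $\la Av_1,v_2\ra\neq0$. Then $\f{h}$ is indecomposable.
\end{lemma}

\begin{proof}
Let $V=V_1\oplus V_2$ be an invariant orthogonal splitting with
$V_1,V_2\neq0$. By Engel's theorem there are non-zero vectors
$u_i\in U\cap V_i$. Choose $v_i\in V_i$ with $\la v_i,u_i\ra=1$. Then
$\la v_i,u_j\ra=\delta_{ij}$, so $v_1,v_2$ are independent modulo $U^\perp$.
But $\la Av_1,v_2\ra=0$ for all $A\in\f{h}$.
\end{proof}

\section{Degenerate holonomy algebras and their profiles}

Let $Y$ be a vector space of dimension at least $2$, with basis $e_i$ and
linear coordinates $u^i$. Let $E$ be an inner product space of any
signature, and put
$$V=Y\oplus E\oplus Y^*,\qquad
\la y+e+\eta,\,y+e+\eta\ra=2\eta(y)+\la e,e\ra.$$
The elements of $\f{so}(V)$ acting trivially on $Y^*$ and on
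$(E\oplus Y^*)/Y^*$ form the algebra
$\f{n}=\Hom(Y,E)\oplus\Lambda^2Y^*$, where $(m,a)$ acts by
$$y\mapsto my+a(y,\cdot),\qquad e\mapsto-\la e,m\,\cdot\,\ra,\qquad
\eta\mapsto0.$$
The summand $\Lambda^2Y^*$ is central, and $[m,m']\in\Lambda^2Y^*$ is given
by
\begin{equation}\label{bracket}
[m,m'](y,z)=\la my,m'z\ra-\la m'y,mz\ra.
\end{equation}
Therefore $\f{h}_{\f{m}}=\f{m}\oplus\Lambda^2Y^*$ is a subalgebra for every
subspace $\f{m}\subset\Hom(Y,E)$. We associate with $\f{m}$ the spaces
\begin{align*}
\f{m}^{(1)}&=\{L\in\Hom(Y,\f{m})\,:\,L(y)z=L(z)y\},\\
\mathcal{F}(\f{m})&=\{N\in\Lambda^2Y^*\otimes\f{m}\,:\,
N(x,y)z+N(y,z)x+N(z,x)y=0\},
\end{align*}
which do not depend on the inner product of $E$.

\begin{definition}
A \textit{profile} of $\f{m}$ is a closed $\f{m}$-valued $2$-form on an open
subset of $Y$ which belongs to $\mathcal{F}(\f{m})$ at every point. We say
that $\f{m}$ is \textit{rigid} if $\f{m}^{(1)}=0$ and every profile on a
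connected open set has polynomial coefficients.
\end{definition}

\begin{lemma}\label{lem profile}
Let $\f{h}\subset\f{n}$ be a holonomy algebra, let $\pi:E\to E_0$ be a
linear map, and put
$\f{m}=\{\pi\circ m:(m,a)\in\f{h}\}\subset\Hom(Y,E_0)$. If $\f{m}$ is rigid,
then it has a polynomial profile whose values span $\f{m}$.
\end{lemma}

\begin{proof}
In the notation of Theorem \ref{thm AS}, let $\theta_Y$ be the $Y$-component
of $\theta$ and write $\omega=(\mu,\alpha)$. Then $d\theta_Y=0$, and the
$\Hom(Y,E)$-component of $\Omega$ is $d\mu$. Hence $N=\pi\circ d\mu$ is a
closed $2$-form on $Q$ whose values span $\f{m}$. The $E$-component of
$\Omega\wedge\theta=0$ gives
\begin{equation}\label{wedge N}
N\wedge\theta_Y=0.
\end{equation}
Let $Z\in\ker\theta_Y$. Evaluating \eqref{wedge N} on $Z,X_1,X_2$ we get
$$N(Z,X_1)\,\theta_Y(X_2)=N(Z,X_2)\,\theta_Y(X_1).$$
As $\theta_Y$ is onto, $N(Z,X_1)=0$ when $X_1\in\ker\theta_Y$. Thus
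$N(Z,\cdot)$ descends to a map $Y\to\f{m}$, and this map lies in
$\f{m}^{(1)}=0$. So $i_ZN=0$.

On the universal cover of $Q$ we have $\theta_Y=du$ for a submersion $u$
into $Y$. The form $N$ is closed and is annihilated by $\ker du$, so it is
locally the pull-back by $u$ of a closed form on an open subset of $Y$. By
\eqref{wedge N} this form is a profile, and hence it is polynomial. Since
$u$ is open, the polynomial forms obtained on overlapping open sets
coincide. By connectedness $N$ is the pull-back of a single polynomial
profile, whose values must span $\f{m}$.
\end{proof}

\subsection{The form of the metric}

\begin{theorem}\label{thm metric}
If $\f{m}\subset\Hom(Y,E)$ has a polynomial profile whose values span
$\f{m}$, then $\f{h}_{\f{m}}$ is the holonomy algebra of a geodesically
complete metric on $V$ with polynomial coefficients. If $\f{m}$ is rigid,
the existence of such a profile is also necessary for $\f{h}_{\f{m}}$ to be
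a holonomy algebra.
\end{theorem}

\begin{proof}
Necessity is Lemma \ref{lem profile}. Conversely, let $N$ be a polynomial
profile whose values span $\f{m}$. Choose a polynomial $\f{m}$-valued
$1$-form $\mu$ on $Y$ with $d\mu=N$, and consider the $E$-valued forms
$\mu_i=\mu e_i$ and $N_i=Ne_i$. Since $\sum_iN_i\wedge du^i=0$, there is a
polynomial $E$-valued $1$-form $\beta$ on $Y$ with
$d\beta=-\sum_i\mu_i\wedge du^i$. Let $(u,x,v)$ be the coordinates of
$Y\oplus E\oplus Y^*$. Given polynomials $\psi_i(u)$, we define the coframe
$$\theta^i=du^i,\qquad \theta_E=dx+\beta,\qquad
\theta_i=dv_i-\la\mu_i,x\ra+\psi_i\,du^i$$
and the Walker metric (cf. \cite{Wal})
\begin{equation}\label{metric}
g=2\sum_i\theta^i\theta_i+\la\theta_E,\theta_E\ra.
\end{equation}

For a form $\omega=(\mu,\alpha)$, the $Y$- and $E$-components of
$d\theta+\omega\wedge\theta=0$ hold by the choice of $\beta$. The
$Y^*$-component is
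$d\theta_i-\la\mu_i\wedge\theta_E\ra+\sum_j\alpha_{ji}\wedge du^j=0$, that
is,
\begin{equation}\label{alpha}
\sum_j\alpha_{ji}\wedge du^j=\la N_i,x\ra+\la\mu_i\wedge\beta\ra
-d\psi_i\wedge du^i.
\end{equation}
The right-hand side is a combination of the forms $du^j\wedge du^l$.
Skew-symmetrization $Y^*\otimes\Lambda^2Y^*\to\Lambda^2Y^*\otimes Y^*$ is
bijective, so \eqref{alpha} has a unique solution
$\alpha_{ij}=-\alpha_{ji}$ which is a combination of the $du^l$. Its
coefficients are polynomials in $(u,x)$, and it depends linearly on the
right-hand side. Thus the Levi-Civita connection form of $g$ is the
$\f{h}_{\f{m}}$-valued form $\omega=(\mu,\alpha)$, and
$$\Omega=(N,\ d\alpha+\mu\wedge\mu).$$

Take $\psi_j=\sum_{i<j}(u^i)^{\ell+2}$. The contribution of the $\psi_j$ to
$\alpha_{ij}$, for $i<j$, is $(\ell+2)(u^i)^{\ell+1}du^j$. Their
contribution to $\Omega$ is therefore
$$(\ell+2)(\ell+1)\sum_{i<j}(u^i)^{\ell}\,
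(du^i\wedge du^j)\otimes(du^i\wedge du^j).$$
Let $\ell$ exceed the degrees of all the other terms of $\Omega$. The span
of the values of a polynomial map contains its coefficients, so the values
of $\Omega$ span $\Lambda^2Y^*$ as well as a complement of it. Hence they
span $\f{h}_{\f{m}}$.

The holonomy algebra $\f{hol}$ is contained in $\f{h}_{\f{m}}$, and contains
a conjugate of each value of $\Omega$ by an element of
$\exp\f{h}_{\f{m}}$. Such a conjugation changes an element only by a term in
$[\f{h}_{\f{m}},\f{h}_{\f{m}}]\subset\Lambda^2Y^*$. It follows that
$\f{hol}$ projects onto $\f{m}$, and so
$[\f{h}_{\f{m}},\f{h}_{\f{m}}]=[\f{hol},\f{hol}]\subset\f{hol}$. Therefore
$\f{hol}$ contains all values of $\Omega$, and $\f{hol}=\f{h}_{\f{m}}$.

Finally, the geodesic equation reads
$\frac{d}{dt}\theta(\dot\gamma)=-\omega(\dot\gamma)\theta(\dot\gamma)$. It
shows that $u$ is affine in $t$. Then $\theta_E(\dot\gamma)$, $x$,
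$\theta_i(\dot\gamma)$ and $v$ are obtained, in this order, by integrating
polynomials in $t$. So $g$ is complete.
\end{proof}

\begin{corollary}\label{cor order}
Every profile $N$ with homogeneous polynomial coefficients of degree $k$ is
the $\f{m}$-component of an element of $K^k(\f{h}_{\f{m}})$.
\end{corollary}

\begin{proof}
The construction of \eqref{metric} does not use the spanning hypothesis.
Carry it out with $\psi_i=0$, and with $\mu$ and $\beta$ homogeneous of
degrees $k+1$ and $k+2$. By \eqref{alpha}, $\omega=\omega_0+\dots$, where
$\omega_0$ is homogeneous of degree $k+1$ and the dots are terms of higher
degree. Hence $\Omega=d\omega_0+\dots$. The coframe $\theta$ is the identity
of $V$ at the origin, so the lowest order term of $\Omega\wedge\theta=0$
says that $d\omega_0$ belongs to $K(\f{h}_{\f{m}})$ at each point. This form
is closed, and its $\f{m}$-component is $N$.
\end{proof}

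\subsection{The algebras $\f{h}_{k,r}$}

Rigid subspaces will be produced by the following device.

\begin{lemma}\label{lem rank}
Let $\f{m}$ be a vector space, and let $\mathcal{Z}\subset\f{m}\otimes Y$ be
a subspace whose non-zero elements have rank at least $3$. Put
$E=(\f{m}\otimes Y)/\mathcal{Z}$ and $my=[m\otimes y]$. This embeds $\f{m}$
in $\Hom(Y,E)$, the images of the elements of $\f{m}$ span $E$, and
$\f{m}^{(1)}=0$.
\end{lemma}

\begin{proof}
A tensor of rank at most $2$ which vanishes in $E$ is zero. This gives
injectivity. If $L\in\f{m}^{(1)}$ and $y,z$ are independent, it also gives
$L(y)\otimes z-L(z)\otimes y=0$, whence $L(y)=0$. The remaining assertion is
clear.
\end{proof}

Let $Y=\R^3$, and let $\mathcal{P}_k$ be the space of homogeneous
polynomials of degree $k$ in $t=(t_1,t_2,t_3)$. For $k\geq0$ and $r\geq1$ we
put
$$\f{m}_{k,r}=\mathcal{P}_{k+1}\otimes\R^r,\qquad
\mathcal{Z}=\Bigl\{\sum_{i=1}^3(t_if)\otimes e_i\,:\,
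f\in\mathcal{P}_k\otimes\R^r\Bigr\}.$$
If $f\neq0$, then $t_1f,t_2f,t_3f$ are linearly independent, so Lemma
\ref{lem rank} applies. The resulting space $E$ has dimension
$$3r\binom{k+3}{2}-r\binom{k+2}{2}=r(k+2)(k+4).$$
We give $E$ an arbitrary inner product, and define
$\f{h}_{k,r}=\f{m}_{k,r}\oplus\Lambda^2Y^*$. If $E$ is Euclidean, then $V$
has index $3$.

We recall a classical fact on Killing tensors of Euclidean space (see
\cite{Tho}). On a connected open subset of $\R^3$, the smooth
$\mathcal{P}_k$-valued solutions of
\begin{equation}\label{killing}
\sum_{i=1}^3t_i\frac{\partial f}{\partial u^i}=0
\end{equation}
are polynomial in $u$, and form a space of dimension
$d_k=\frac{1}{12}(k+1)(k+2)^2(k+3)$. For $k=0$ this only says that they are
the constants.

\begin{theorem}\label{thm main}
The algebra $\f{h}_{k,r}$ is an indecomposable non-symmetric Berger algebra
of order $k$. If $r>d_k$, it is not a holonomy algebra. Moreover,
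$\f{h}_{0,r}$ is a holonomy algebra if and only if $r=1$.
\end{theorem}

\begin{proof}
A vector annihilated by $\Lambda^2Y^*$ has zero $Y$-component. If it is also
annihilated by $\f{m}_{k,r}$, its $E$-component is orthogonal to all of $E$.
So Lemma \ref{lem indec} applies with $U=Y^*$.

Put $\sigma_1=du^2\wedge du^3$, $\sigma_2=du^3\wedge du^1$,
$\sigma_3=du^1\wedge du^2$. An element $\sum_i\sigma_i\otimes n_i$ of
$\Lambda^2Y^*\otimes\f{m}_{k,r}$ lies in $\mathcal{F}(\f{m}_{k,r})$ if and
only if $\sum_in_i\otimes e_i\in\mathcal{Z}$. Hence the profiles are the
forms
$$N=\sum_{i=1}^3\sigma_i\otimes t_if,\qquad f=(f_1,\dots,f_r),$$
where each $f_s$ solves \eqref{killing}, this being the condition $dN=0$. In
particular $\f{m}_{k,r}$ is rigid.

For every $j\geq0$, the forms
$(u^i)^j(du^i\wedge du^l)\otimes(du^i\wedge du^l)$ belong to
$K^j(\f{h}_{k,r})$, and their values span $\Lambda^2Y^*$. So $\f{h}_{k,r}$
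is non-symmetric. For $b\in\R^3$, the function $\det(u,t,b)^k$ is a solution
of \eqref{killing}, homogeneous of degree $k$ in $u$. The values of these
solutions include the $k$-th powers of all linear forms in $t$, and thus
span $\mathcal{P}_k$. Placing them in each of the $r$ components, we obtain
homogeneous profiles of degree $k$ whose values together span
$\f{m}_{k,r}$. By Corollary \ref{cor order}, $\f{h}_{k,r}$ is a Berger
algebra of order $k$.

If $r>d_k$, the components of any polynomial profile satisfy a relation
$\sum_s\lambda_sf_s=0$ with $0\neq\lambda\in(\R^r)^*$. The values of that
profile lie in the proper subspace $\mathcal{P}_{k+1}\otimes\ker\lambda$. By
Lemma \ref{lem profile}, $\f{h}_{k,r}$ is not a holonomy algebra. Since
$d_0=1$, this covers $\f{h}_{0,r}$ for $r\geq2$. For $r=1$ the profile
$\sum_i\sigma_i\otimes t_i$ spans $\f{m}_{0,1}$, and Theorem
\ref{thm metric} provides a metric.
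\end{proof}

The smallest of these examples is the nine-dimensional algebra
$\f{h}_{0,2}\subset\f{so}(3,19)$.

\begin{corollary}\label{cor all}
If $p,q\geq3$ and $p+q\geq22$, then $\f{so}(p,q)$ contains an indecomposable
non-symmetric Berger algebra which is not a holonomy algebra.
\end{corollary}

\begin{proof}
Let $E$ be the $16$-dimensional space used for $\f{h}_{0,2}$. Choose its
inner product, and an inner product space $E'$, so that the orthogonal sum
$E\oplus E'$ has signature $(p-3,q-3)$. Consider
$\f{h}=\f{h}_{0,2}\oplus\Hom(Y,E')$ acting on
$Y\oplus(E\oplus E')\oplus Y^*$. The new summand is spanned by decomposable
$2$-forms, so $\f{h}$ is again a non-symmetric Berger algebra. It is
indecomposable by Lemma \ref{lem indec}. Lemma \ref{lem profile}, applied to
the projection $E\oplus E'\to E$, shows that it is not a holonomy algebra.
\end{proof}

\section{A Berger algebra with a surjective curvature tensor}

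In the previous examples the algebra is spanned by several curvature tensors
which cannot all occur in one metric. One might hope that the difficulty
disappears when a single $R\in K(\f{h})$ maps $\Lambda^2V$ onto $\f{h}$. We
now show that it does not. In this section indices run from $1$ to $3$, the
summation convention is in force, and $\varepsilon$ is the Levi-Civita
symbol.

Let $W$ be the $17$-dimensional space of triples $(y^k,z^k_i,w^{kl})$ with
$z$ traceless and $w$ symmetric. For $\xi,v\in\R^3$, let $\rho(\xi,v)$ be
the endomorphism of $W$ sending $(y,z,w)$ to
$$\Bigl(0,\ \ \xi_iy^k-\tfrac13\delta^k_i\xi_jy^j,\ \
\varepsilon^{kij}\xi_iz^l_j+\varepsilon^{lij}\xi_iz^k_j+v^ky^l+v^ly^k\Bigr).$$
The product $\rho(\xi,v)\rho(\xi',v')$ equals $\rho(0,\xi\times\xi')$,
because the trace term is skew in $k,l$ and cancels. Hence
$$[\rho(\xi,v),\rho(\xi',v')]=\rho(0,2\,\xi\times\xi'),$$
and the image $\f{g}$ of $\rho$ is a six-dimensional subalgebra of
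$\f{gl}(W)$ consisting of nilpotent endomorphisms.

Let $\theta=(\theta^k,\theta^k_i,\theta^{kl})$ be a $W$-valued $1$-form with
$\theta^1,\theta^2,\theta^3$ pointwise independent. We put
$$\sigma_i=\tfrac12\varepsilon_{ijk}\theta^j\wedge\theta^k,\qquad
\Psi^k=\theta^j\wedge\theta^k_j,$$
so that $\varepsilon^{kij}\sigma_i=\theta^j\wedge\theta^k$.

\begin{lemma}\label{lem bianchi}
A $\f{g}$-valued $2$-form $\Omega=\rho(F,G)$ satisfies
$\Omega\wedge\theta=0$ if and only if
\begin{equation}\label{FG}
F_i=c\,\sigma_i,\qquad G^k=c\,\Psi^k+a\wedge\theta^k
\end{equation}
for a function $c$ and a $1$-form $a$. These are unique, and hence smooth.
\end{lemma}

\begin{proof}
The second component of $\Omega\wedge\theta=0$ is
$F_i\wedge\theta^k=\frac13\delta^k_iF_j\wedge\theta^j$. By Lemma
\ref{lem wedge}(1), the equations with $i\neq k$ say that each $F_i$ is a
multiple of $\sigma_i$. Those with $i=k$ say that the three factors agree.
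So this component is equivalent to $F_i=c\sigma_i$. In that case
$$\varepsilon^{kij}F_i\wedge\theta^l_j
=c\,\theta^j\wedge\theta^k\wedge\theta^l_j=-c\,\Psi^l\wedge\theta^k.$$
With $H^k=G^k-c\Psi^k$, the third component becomes
$$H^k\wedge\theta^l+H^l\wedge\theta^k=0.$$
It holds if $H^k=a\wedge\theta^k$. Conversely, assume that it holds, and
work at one point. Taking $k=l$ we get $H^1=a^1\wedge\theta^1$,
$H^2=a^2\wedge\theta^2$ and $H^3=a^3\wedge\theta^3$ for some covectors
$a^k$. Taking $k\neq l$ we get
$a^k-a^l\in\mathrm{span}\{\theta^k,\theta^l\}$. Each $a^k$ may be changed by
a multiple of $\theta^k$, so we can arrange $a^1=a^2=a$. Then $a^3-a$ lies
in
$\mathrm{span}\{\theta^1,\theta^3\}\cap\mathrm{span}\{\theta^2,\theta^3\}$,
and we can arrange $a^3=a$ as well. Uniqueness is clear.
\end{proof}

\begin{proposition}\label{prop quad}
Let $\omega=\rho(A,B)$ be a $\f{g}$-valued $1$-form on a connected manifold,
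with $d\theta+\omega\wedge\theta=0$. Then $dA=0$.
\end{proposition}

\begin{proof}
The curvature $d\omega+\omega\wedge\omega$ is $\rho(F,G)$, where
$$F_i=dA_i,\qquad G^k=dB^k+\varepsilon^{kij}A_i\wedge A_j.$$
Its wedge product with $\theta$ vanishes, so \eqref{FG} holds. Put
$\Phi=A_j\wedge\theta^j$. The first two structure equations are
$$d\theta^k=0,\qquad
d\theta^k_j=-A_j\wedge\theta^k+\tfrac13\delta^k_j\Phi.$$
From $dF_i=0$ we get $dc\wedge\sigma_i=0$, so $c$ is constant by Lemma
\ref{lem wedge}(3). We compute
\begin{align*}
dG^k&=2\varepsilon^{kij}F_i\wedge A_j
=2c\,\theta^j\wedge\theta^k\wedge A_j=2c\,\Phi\wedge\theta^k,\\
d\Psi^k&=\theta^j\wedge A_j\wedge\theta^k-\tfrac13\theta^k\wedge\Phi
=-\tfrac43\,\Phi\wedge\theta^k.
\end{align*}
Differentiating the second equation of \eqref{FG} now gives
$$\Bigl(da-\tfrac{10}{3}c\,\Phi\Bigr)\wedge\theta^k=0,\qquad k=1,2,3.$$
By Lemma \ref{lem wedge}(2), $da=\frac{10}{3}c\,\Phi$. On the other hand
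$d\Phi=F_j\wedge\theta^j=3c\,\theta^1\wedge\theta^2\wedge\theta^3$.
Therefore
$$0=d(da)=10\,c^2\,\theta^1\wedge\theta^2\wedge\theta^3,$$
and $c=0$.
\end{proof}

We pass to a metric example as in the Riemann extension of Patterson and
Walker \cite{PW}. Let $V=W\oplus W^*$ with its natural neutral inner
product. The stabilizer of $W^*$ in $\f{so}(V)$ is
$\f{gl}(W)\ltimes\Lambda^2W^*$.

\begin{theorem}\label{thm quad}
The algebra $\f{h}=\f{g}\ltimes\Lambda^2W^*\subset\f{so}(17,17)$ is
indecomposable and non-symmetric, and some $R\in K(\f{h})$ maps $\Lambda^2V$
onto $\f{h}$. However, $\f{h}$ is not a holonomy algebra.
\end{theorem}

\begin{proof}
Lemma \ref{lem indec} applies with $U=W^*$. If $x^1,\dots,x^{17}$ are linear
coordinates on $W$, then
$x^1(dx^1\wedge dx^2)\otimes(dx^1\wedge dx^2)\in K^1(\f{h})$.

Take for $\theta$ the identity of $W$. By Lemma \ref{lem bianchi}, the
tensor $\rho(\sigma,\Psi)\in\Lambda^2W^*\otimes\f{g}$ satisfies the first
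Bianchi identity. Write it as $\sum_{s=1}^6\varphi_s\otimes X_s$, where the
$X_s$ form a basis of $\f{g}$ and the $\varphi_s$ are the six linearly
independent forms $\sigma_i,\Psi^k$. Regarding $X_s$ as a $2$-form on $V$,
the Bianchi identity reads $\sum_s\varphi_s\wedge X_s=0$. Hence
$$R=\sum_{s=1}^6(\varphi_s\otimes X_s+X_s\otimes\varphi_s)+R_1,\qquad
R_1=\sum_{\alpha<\beta}(dx^\alpha\wedge dx^\beta)\otimes
(dx^\alpha\wedge dx^\beta),$$
belongs to $K(\f{h})$. It is onto $\f{h}$ provided it is non-degenerate as a
bilinear form on $\f{h}^*=\f{g}^*\oplus\Lambda^2W$. Let
$(\lambda_1,\lambda_2)$ be in its kernel. Then $\varphi_s(\lambda_2)=0$ for
all $s$, and
$$\sum_s\lambda_1(X_s)\varphi_s+R_1(\lambda_2,\cdot)=0.$$
Evaluating on $\lambda_2$ gives $\lambda_2=0$, because $R_1$ is positive
definite. Then $\lambda_1=0$, because the $\varphi_s$ are independent.

Suppose that $\f{h}$ is a holonomy algebra. It acts on $V/W^*=W$ through
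$\f{g}$. So the forms of Theorem \ref{thm AS}, reduced modulo $W^*$ and
$\Lambda^2W^*$ respectively, satisfy the hypothesis of Proposition
\ref{prop quad} on $Q$. All values of $\Omega$ then lie in the proper
subspace $\rho(0,\R^3)\oplus\Lambda^2W^*$, contradicting Theorem
\ref{thm AS}.
\end{proof}

\section{The pseudo-K\"ahler and pseudo-hyper-K\"ahler case}

We return to the setting of Section $3$ and take $Y=\HH$, regarded as a
right $\HH$-module and identified with $Y^*$ by its Euclidean product. Let
$J_1,J_2,J_3$ be the left multiplications by $i,j,k$, and put
$$\kappa_a=\la J_a\,\cdot,\cdot\ra,\qquad
\f{a}=\mathrm{span}\{\kappa_1,\kappa_2,\kappa_3\}\subset\Lambda^2Y^*.$$
We orient $Y$ so that the $\kappa_a$ are self-dual. If $E$ is a right
$\HH$-module with a quaternion-Hermitian inner product, so is $V$. The
$\HH$-linear elements of $\f{n}$ then form the subalgebra
$\Hom_{\HH}(Y,E)\oplus\f{a}$.

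Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the standard basis of $\R^3$, and
let
$$\mathcal{Z}=\Bigl\{\sum_a\epsilon_a\otimes J_ay\,:\,y\in Y\Bigr\}
\subset\R^3\otimes Y.$$
This is a right $\HH$-submodule whose non-zero elements have rank $3$. We
identify $E_0=(\R^3\otimes Y)/\mathcal{Z}$ with
$\mathcal{Z}^\perp\cong\HH^2$, and put
$$m_ay=[\epsilon_a\otimes y],\qquad
\f{m}_0=\mathrm{span}\{m_1,m_2,m_3\}\subset\Hom_{\HH}(Y,E_0).$$
By Lemma \ref{lem rank}, $\f{m}_0^{(1)}=0$.

\begin{lemma}\label{lem hk}
The space $\mathcal{F}(\f{m}_0)$ is spanned by
$N_0=\sum_a\kappa_a\otimes m_a$.
\end{lemma}

\begin{proof}
For a $2$-form $\lambda$ on $Y$, let $\Lambda$ be the skew endomorphism with
$*\lambda=\la\Lambda\,\cdot,\cdot\ra$. For every $1$-form $\eta$ we have
$*(\lambda\wedge\eta)=\pm\,\eta\circ\Lambda$, with a universal sign. Hence,
for any linear maps $n_a$ from $Y$ to a vector space,
\begin{equation}\label{star}
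\sum_a\lambda_a\otimes n_a\ \text{ satisfies the cyclic identity}
\iff\sum_an_a\circ\Lambda_a=0.
\end{equation}
For $n_a=m_a$ this says that
$\sum_a\epsilon_a\otimes\Lambda_ay\in\mathcal{Z}$ for all $y$. Equivalently,
$\Lambda_a=J_a\phi$ for a single endomorphism $\phi$. The three maps
$J_a\phi$ are skew if and only if $\phi^T=J_a\phi J_a^{-1}$ for $a=1,2,3$.
In that case $\phi$ commutes with $J_a^{-1}J_b$ for $a\neq b$, and so with
$J_1,J_2,J_3$. Thus $\phi$ is a right multiplication and $\phi^T=\phi$,
which means that $\phi$ is a real scalar. Conversely, every real scalar
gives a solution.
\end{proof}

For $r\geq1$ and a quaternion-Hermitian space $E'$, possibly zero, we put
$E=E_0^{\oplus r}\oplus E'$ and
$$\f{s}_r(E')=\f{m}_0^{\oplus r}\oplus\Hom_{\HH}(Y,E')\oplus\f{a}.$$
This is an algebra of $\HH$-linear skew endomorphisms of $V$.

\begin{theorem}\label{thm hk}
The algebra $\f{s}_r(E')$ is an indecomposable non-symmetric Berger algebra.
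If $r\geq2$, it is not a holonomy algebra. In particular, for all $p\geq1$
and $q\geq5$, the algebra $\f{sp}(p,q)\subset\f{su}(2p,2q)$ contains an
indecomposable non-symmetric Berger algebra which is not a holonomy algebra.
\end{theorem}

\begin{proof}
For $y\neq0$ the vectors $J_ay$ span the Euclidean orthogonal complement of
$y$. So for independent $y,z$ some $\kappa_a(y,z)$ is non-zero. The images
of the elements of $\f{m}_0^{\oplus r}\oplus\Hom_{\HH}(Y,E')$ span $E$.
Hence Lemma \ref{lem indec} applies with $U=Y^*$.

If $\sum_a\kappa_a\otimes n_a$ satisfies the cyclic identity, then
$\sum_a\kappa_a\wedge n_a=0$ as a $4$-form on $V$. So
$\sum_a(\kappa_a\otimes n_a+n_a\otimes\kappa_a)$ is a curvature tensor.
Applied to $N_0$ in any of the $r$ summands, this gives a tensor $R_0$ whose
image is the sum of that copy of $\f{m}_0$ and $\f{a}$. By \eqref{star} it
also applies to $\kappa_1\otimes m+\kappa_2\otimes mJ_3$ for
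$m\in\Hom_{\HH}(Y,E')$, since $J_3J_2=-J_1$. The image of the resulting
tensor contains $m$. Thus $\f{s}_r(E')$ is a Berger algebra.

The complex form $\tau=\kappa_2+\sqrt{-1}\,\kappa_3$ satisfies
$\tau\wedge\tau=0$. Hence $\tau=dw\wedge dz$ for some complex-valued linear
functions $w,z$ on $Y$. Then $\mathrm{Re}(w\,\tau\otimes\tau)$ is a non-zero
element of $K^1(\f{s}_r(E'))$.

Now let $\pi$ be the projection onto $E_0^{\oplus r}$, and put
$\f{m}=\f{m}_0^{\oplus r}$. The conditions defining $\f{m}^{(1)}$ and
$\mathcal{F}(\f{m})$ split over the $r$ summands. So $\f{m}^{(1)}=0$, and by
Lemma \ref{lem hk} every profile has the form $(c_1N_0,\dots,c_rN_0)$ for
some functions $c_s$. Closedness means that
$$dc_s\wedge\kappa_a=0,\qquad a=1,2,3.$$
As $\kappa_a$ has rank $4$, the $c_s$ are locally constant. Therefore
$\f{m}$ is rigid, and the values of a polynomial profile span at most $3$ of
its $3r$ dimensions. For $r\geq2$, Lemma \ref{lem profile} shows that
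$\f{s}_r(E')$ is not a holonomy algebra. The last assertion is the case
$r=2$, $E'=\HH^{p-1,q-5}$.
\end{proof}

\begin{remark}
The hypothesis $r\geq2$ cannot be dropped. We have
$$\la m_ay,m_bz\ra=\delta_{ab}\la y,z\ra-\tfrac13\la J_ay,J_bz\ra,$$
so \eqref{bracket} gives
$[m_a,m_b]=-\frac23\sum_c\varepsilon_{abc}\kappa_c$. It follows that $R_0$
is invariant under $\f{s}_1(0)$, which is also its image. By Cartan's
construction, $\f{s}_1(0)$ is then the holonomy algebra of a
pseudo-hyper-K\"ahler symmetric space of signature $(4,12)$. Such a space
with non-abelian holonomy was first found by Kath and Olbrich \cite{KO}.
\end{remark}

The table collects the examples in their least index or dimension.

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Algebra & Signature & Further property\\
\hline
$\f{h}_{0,2}$ & $(3,19)$ & dimension $9$\\
$\f{h}_{k,r}$, $r>d_k$ & $(3,\,3+r(k+2)(k+4))$ & Berger of order $k$\\
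$\f{g}\ltimes\Lambda^2W^*$ & $(17,17)$ & surjective curvature tensor\\
$\f{s}_2(0)$ & $(4,20)$ & contained in $\f{sp}(1,5)$\\
\hline
\end{tabular}
\end{center}

\begin{remark}
A torsion-free connection whose holonomy algebra lies in $\f{so}(V)$ is a
Levi-Civita connection on the universal cover. So none of these algebras is
the holonomy algebra of a torsion-free connection either. The index of a
pseudo-K\"ahler metric is even, and Berger's criterion is sufficient in
index $0$ and, by \cite{Gal2}, in index $2$. Hence index $4$ in Theorem
\ref{thm hk} is optimal. For general metrics we make no claim about index
$2$ or about dimensions below $22$. We also leave open whether an algebra
which is a Berger algebra of all orders at once must be a holonomy algebra.
\end{remark}

\end{document}
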